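\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On stochastic Leray-$\alpha$ and Euler equations\\ with rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barbato, Bessaih and Ferrario proved that the 3D inviscid Leray-$\alpha$
model with transport noise is well posed in law. We prove strong existence
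and pathwise uniqueness, and with rougher noises we weaken or remove the
filter $(1-\alpha\Delta)^{-p}$. For every initial velocity of finite energy,
global well posedness holds down to $p=1/4$ in 3D and to $p=0$, the Euler
equations, in 2D. The 3D Euler equations with a Kraichnan noise of small
H\"older exponent are locally well posed for data in $H^s$, $s>1/2$, and
globally with high probability if the noise is strong.
\end{abstract}

\section{Introduction}
An ideal incompressible fluid on the torus $\mathbb T=(\R/2\pi\Z)^d$,
$d=2,3$, obeys the Euler equations
\[
 \frac{\partial v}{\partial t}+(v\cdot\nabla)v+\nabla\pi=0,
 \qquad \text{div}\ v=0 .
\]
An initial velocity of finite energy may give rise to infinitely many weak
solutions, even if the energy is required not to increase \cite{Sz}.
Following Leray, one can smooth the transporting velocity; smoothing by
$(1-\alpha\Delta)^{-1}$ gives the Leray-$\alpha$ model \cite{CHOT}.
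We study the stochastic system
\begin{equation}\label{spde}
\left\{
\begin{array}{l}
 dv+(u\cdot\nabla)v\,dt+(\circ\, dW\cdot\nabla)v+\nabla d\pi=0\\
 u=(1-\alpha\Delta)^{-p}v\\
 \text{div}\ v=0
\end{array}
\right.
\end{equation}
where $\alpha>0$, $p\ge0$, and $W(t,x)=\sum_h\sigma_he^{ih\cdot x}W_h(t)$ is
a divergence free field, Brownian in time, with $\sum_h\sigma_h^2<\infty$.
The Stratonovich noise does no work on the fluid, at least formally.
For $p=0$, \eqref{spde} is the stochastic Euler system.

Barbato, Bessaih and Ferrario \cite{BBF} considered $d=3$, $p=1$ and
$\sigma_h=\sigma(1+\alpha|h|^2)^{-1}$. For data of finite energy they proved
existence and uniqueness in law of solutions whose energy stays below its
initial value. Their proof absorbs $u$ into the noise by the Girsanov
theorem. It extends to $\sigma_h=\sigma(1+\alpha|h|^2)^{-p}$ as long as these
coefficients are square summable, that is for $p>d/4$. It gives neither
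pathwise uniqueness nor information on the Euler equations, and the limit
$\alpha\to0$ is left as a question in \cite{BBF}.

We take $\sigma_h^2$ of order $|h|^{-d-2\gamma}$ with $0<\gamma<1$
(Kraichnan noise), or of order $|h|^{-d}(\log|h|)^{-1-\beta}$ with
$0<\beta<\frac12$, in which case we set $\gamma=0$. We prove the following.
\begin{itemize}
\item If $p>\frac{d-2}4+\gamma$, every initial velocity of finite energy
generates a global strong solution, pathwise unique among all solutions of
bounded energy. The 3D model of \cite{BBF} is the case $p=1$,
$\gamma=\frac12$.
\item If $\gamma=0$, the same holds at the endpoint $p=\frac{d-2}4$, with
uniqueness in a class slightly larger than $L^\infty_tL^2_x\cap L^2_tH^1_x$.
For $d=2$ these are the Euler equations with arbitrary data in $L^2$.
\item For the 3D Euler equations with data in $H^s$, $s>\frac12$, and small
$\gamma>0$, there is a unique maximal solution. The probability that it is
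global tends to one as the intensity of the noise grows.
\item In both dimensions the Leray-$\alpha$ solutions converge to these Euler
solutions as $\alpha\to0$.
\end{itemize}
The precise statements are Theorems \ref{main}, \ref{euler3} and
\ref{limit}. For the 3D Euler equations we do not obtain global solutions
with probability one.

The Girsanov method was carried over to 2D models in vorticity form by
Galeati and Luo \cite{GL}, and scaling limits of the Leray-$\alpha$ model
were studied in \cite{LT1}. Our starting point is instead the discovery of
Coghi and Maurelli \cite{CM} that a rough Kraichnan noise is coercive in a
negative Sobolev norm, and that this yields pathwise uniqueness. The Fourier
form of this estimate for scalars on $\R^d$ is due to Galeati, Grotto and
Maurelli \cite{GGM}; see \cite{BGM} for a linear vector model. For the 2D
Euler equations, the works \cite{CM,JL,BG,GLP} give pathwise uniqueness when
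the initial vorticity is in $L^q$ with $q>1$; the widest range,
$q\ge1/(1-\gamma)$, is that of Bagnara and Galeati \cite{BG}. On the torus,
Rowan \cite{Ro} treats passive scalars and Luo and Tang \cite{LT2} treat
vorticity in $L^2$. In these 2D Euler models the noise transports the
vorticity. In \eqref{spde} it transports the velocity, so the equations are
different, and we need no assumption on the initial vorticity.

In 3D, transport noise is known to delay or prevent blow-up with high
probability in the presence of viscosity \cite{FL,A1,A2}. For the Euler
equations, results of this kind use other noises: linear multiplicative
\cite{GV}, superlinear \cite{BMX}, or of pseudo-transport type \cite{JR}.
With smooth transport noise, weak solutions are not unique \cite{HLP}.
We know of no earlier global well posedness result, with high probability,
for the 3D Euler equations with pure transport noise.

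Our results on the Euler equations rest on one observation. When $\gamma$ is
small or zero, the noise sends most of the energy that leaves a Fourier mode
directly to much higher modes. This loss dominates the exchanges between
comparable modes, and also the fluctuations of the energy of a dyadic shell.
At the endpoint it gives a gain of one derivative up to a logarithm, which is
enough for the uniqueness argument of Yudovich \cite{Yu}. In 3D it makes a
power of a Besov norm of \emph{positive} order a supermartingale, as long as
this norm is small. Sums of powers of the mean energies $\E|v_k|^2$ are used
in \cite{Ro,LT2}; we use powers of the random energies of the shells.

Section 2 contains the notation and the estimates of the nonlinear term.
In Section 3 we write \eqref{spde} in Fourier components. Section 4 is about
the effect of the linear terms. The main results are proved in Section 5 and
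translated back to \eqref{spde} in Section 6. A lattice sum is computed in
the Appendix.

\section{Functional setting}
Let $d\in\{2,3\}$. The indices $h,k,q$ run over $\Z^d\setminus\{0\}$, and
terms with a vanishing index are omitted from all sums. For $x,z\in\C^d$ we
write $x\cdot z=\sum_jx^{(j)}z^{(j)}$ and $|x|^2=x\cdot\overline x$. For real
$x\ne0$, $P_x$ is the orthogonal projection onto $x^\perp$. If $h+q=k$, then
\begin{equation}\label{geom}
 P_hk=P_hq,\qquad |P_hk|\le\min(|k|,|q|),\qquad |h|\,|P_hk|=|q|\,|P_qk| .
\end{equation}

We identify a real, divergence free field of mean zero with its Fourier
coefficients. Thus $H^r$ is the space of sequences $Z=(Z_k)$ in $\C^d$ with
\[
 k\cdot Z_k=0,\qquad Z_{-k}=\overline{Z_k},\qquad
 \|Z\|_r^2:=\sum_k|k|^{2r}|Z_k|^2<\infty .
\]
We set $H=H^0$, $\|Z\|=\|Z\|_0$ and
$\langle Z,Z'\rangle=\sum_kZ_k\cdot\overline{Z'_k}\in\R$.
A \emph{weight} is a bounded, even, nonnegative sequence $\psi$, and
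$\psi Z=(\psi_kZ_k)$. For $j\ge0$, $\Delta_jZ$ is the restriction of $Z$ to
the shell $\Lambda_j=\{2^j\le|k|<2^{j+1}\}$. Finally,
\[
 \lambda_k=1+\log|k|,\qquad G(Z)=\sum_k|k|^2\lambda_k^{-1/2}|Z_k|^2 .
\]
For $0<\delta\le1$ we have
\begin{equation}\label{log}
 \lambda_k\le\delta^{-1}|k|^\delta,\qquad
 \|Z\|_{1-\delta}^2\le\delta^{-1/2}G(Z).
\end{equation}
The positive constants $c,C$ may change from line to line.

The divergence free part of $(u\cdot\nabla)Z$ has components
\[
 B_k(u,Z)=i\sum_{h+q=k}(k\cdot u_h)P_kZ_q .
\]
For $u,Z\in H$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{crude}
 |B_k(u,Z)|\le|k|\,\|u\|\|Z\|,\qquad
 \|B(u,Z)\|_{-2\kappa}\le C\|u\|\|Z\|\quad(\kappa>d/2).
\end{equation}
Let $\psi$ be a weight. Suppose that $\psi_k\le C|k|^{-2\kappa}$ with
$\kappa>d/2$, or that $Z$ has finite support. Since
$k\cdot u_h=P_hk\cdot u_h$, the substitution $(k,q)\to(-q,-k)$ shows that
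\begin{equation}\label{comm}
 2\langle B(u,Z),\psi Z\rangle=\sum_hu_h\cdot\xi^\psi_h(Z),\qquad
 \xi^\psi_h(Z):=i\sum_{k-q=h}(\psi_k-\psi_q)(Z_q\cdot\overline{Z_k})\,P_hk .
\end{equation}

\begin{lem}\label{tri}
i) Let $p,\rho\ge0$ and $a>0$ satisfy $\rho+2p+2a=1+\frac d2$. Let
$\frac d2<\kappa<1+\frac d2-a$ and $\psi_k=|k|^{-2\kappa}$. Then, for
$u,w,Z\in H$,
\begin{align}
 |\langle B(u,w),\psi w\rangle|&\le C\|u\|_{\rho+2p}\|w\|_{a-\kappa}^2,
 \label{tri1}\\
 |\langle B(u,Z),\psi w\rangle|&\le
 C\|u\|_{a-\kappa+2p}\|Z\|_\rho\|w\|_{a-\kappa}.\label{tri2}
\end{align}
The constant is uniform on compact sets of such parameters.

ii) Let $0<b\le1$ and $\psi_k=\lambda_k^{-b}$. If $Z$ has finite support and
$|u_h|\le|h|^{1-d/2}|Z_h|$, then
\begin{equation}\label{tri3}
 |\langle B(u,Z),\psi Z\rangle|\le
 C\|Z\|\sum_k|k|^2\lambda_k^{-1}\psi_k|Z_k|^2 .
\end{equation}
\end{lem}
\begin{proof}
For $h+q=k$ let $\ell$ and $L$ be the smallest and the largest of
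$|h|,|q|,|k|$; the middle one is at least $L/2$. We claim that for
$\theta>0$
\begin{equation}\label{triad}
 \sum_{h+q=k}\ell^{-d/2}(\ell/L)^\theta|u_h||Z_q||w_k|
 \le C_\theta\|u\|\|Z\|\|w\| .
\end{equation}
By symmetry it suffices to sum the terms with $\ell=|h|$. If
$k\in\Lambda_j$, then $|h|<2^{j+1}$ and $q\in\Lambda_i$ with $|i-j|\le1$.
By Cauchy--Schwarz in $k$ and then in $h$, these terms add up to at most
\[
 2^{-j\theta}\Big(\sum_{|h|<2^{j+1}}|h|^{2\theta-d}\Big)^{1/2}\|u\|\,
 \|\Delta_jw\|\sum_{|i-j|\le1}\|\Delta_iZ\| .
\]
The factor in front of $\|u\|$ is bounded, and summing over $j$ proves
\eqref{triad}.

i) By \eqref{geom}, \eqref{comm} and \eqref{triad}, it is enough to bound
\[
\begin{split}
 S_1&=\min(|k|,|q|)\,|\psi_k-\psi_q|\,|h|^{-\rho-2p}(|q||k|)^{\kappa-a},\\
 S_2&=\min(|k|,|q|)\,|h|^{\kappa-a-2p}|q|^{-\rho}|k|^{-\kappa-a}
\end{split}
\]
by $C\ell^{-d/2}(\ell/L)^\theta$. We use
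$|\psi_k-\psi_q|\le C\ell L^{-2\kappa-1}$ if $\ell=|h|$, and
$|\psi_k-\psi_q|\le\ell^{-2\kappa}$ otherwise. This gives the bound with the
following exponents $\theta$, all of them positive:
\[
\begin{array}{c|ccc}
 &\ell=|h|&\ell=|q|&\ell=|k|\\ \hline
 S_1&2a&1+\frac d2-a-\kappa&1+\frac d2-a-\kappa\\[2pt]
 S_2&\rho+a+\kappa-1&2a+2p&1+\frac d2-a-\kappa
\end{array}
\]

ii) Put $g_k=|k|\lambda_k^{-(1+b)/2}$ and
$S=|h|^{1-d/2}\min(|k|,|q|)|\psi_k-\psi_q|$. By symmetry we may assume
$|q|\le|k|$, and then $|\psi_k-\psi_q|\le\lambda_q^{-1-b}\log(|k|/|q|)$.
If $\ell=|h|$, this gives $S\le C\ell^{-d/2}(\ell/L)^2g_qg_k$.
If $\ell=|q|$, we use $1+\log L\le\lambda_q(1+\log(L/\ell))$ and get
\[
 S\le C\ell^{-d/2}(\ell/L)^{1+d/2}\big(1+\log(L/\ell)\big)^3g_hg_k
 \le C\ell^{-d/2}(\ell/L)\,g_hg_k .
\]
In both cases \eqref{triad} applies.
\end{proof}

\section{The stochastic model in Fourier components}
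Fix a filtered probability space satisfying the usual conditions. Let $W'_h$
be $\C^d$-valued Brownian motions whose real and imaginary parts are standard
and independent. They are mutually independent, apart from the relation
$W'_{-h}=\overline{W'_h}$. Set $W_h=P_hW'_h$. The real coefficients
$\sigma_h=\sigma_{-h}$ always satisfy one of the following conditions as
$|h|\to\infty$, with some $\sigma_*\in(0,\infty)$:
\begin{align}
 |h|^{d+2\gamma}\sigma_h^2&\to\sigma_*, && 0<\gamma<1;\label{Ng}\\
 |h|^d\lambda_h^{1+\beta}\sigma_h^2&\to\sigma_*, && 0<\beta<\tfrac12,\quad
 \gamma:=0.\label{N0}
\end{align}
In both cases $\Sigma:=\sum_h\sigma_h^2<\infty$. We define
\[
 c_{kq}=c_{qk}=\sigma_{k-q}^2|P_{k-q}k|^2
 \le\sigma_{k-q}^2\min(|k|,|q|)^2 .
\]

A \emph{filter of order} $p\ge0$ is a map $U:H\to H$, possibly nonlinear,
such that $U(0)=0$ and
\[
 \|U(Z)-U(Z')\|_{r+2p}\le C_U\|Z-Z'\|_r\qquad\text{for }|r|\le3 .
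\]
The main example is $(1-\alpha\Delta)^{-p}$. With $u=U(v)$, the It\^o form of
\eqref{spde} is
\begin{equation}\label{sys}
 dY_k=-B_k(U(Y),Y)\,dt+d\cL_k(Y),
\end{equation}
where the linear part is
\[
 d\cL_k(Y)=-i\sum_{h+q=k}\sigma_h(k\cdot dW_h)P_kY_q
 -\sum_qc_{kq}P_kP_qY_k\,dt .
\]
The Stratonovich correction is computed in \cite[Section 3]{BBF}. As in that
paper, the It\^o system is the equation that we solve.

\begin{definition}
A process $Y$ with values in $H$ is admissible if its components are
continuous and adapted, $Y(0)$ is deterministic, and $\|Y\|$ is a.s.\ bounded
on bounded time intervals. It is a solution on $[0,\tau]$, for a stopping
time $\tau$, if \eqref{sys} holds up to $\tau$ for every $k$; the solution is
global if $\tau=\infty$. It is energy controlled if $\|Y(t)\|\le\|Y(0)\|$ for
all $t$ a.s., and strong if it is adapted to the augmented filtration of the
Brownian motions.
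\end{definition}

The paths of an admissible process are continuous in $H^r$ for $r<0$, and
$t\mapsto\|Y(t)\|_r$ is lower semicontinuous for every $r$.

For a weight $\psi$ and $z\in\C^d$ with $k\cdot z=0$, set
\[
 Q_\psi(k,z)=\sum_qc_{kq}(\psi_q-\psi_k)|P_qz|^2,\qquad
 \cQ_\psi(Z)=\sum_kQ_\psi(k,Z_k).
\]
The bound on $c_{kq}$ gives
\begin{equation}\label{Qbound}
 |\cQ_\psi(Z)|\le2\Sigma\,\|Z\|^2\sup_k|k|^2\psi_k .
\end{equation}

\begin{prp}\label{ito}
Let $\psi$ be a weight of finite support. Let $Z$ be admissible and satisfy
$dZ_k=-f_k\,dt+d\cL_k(Z)$ whenever $\psi_k\ne0$. Then
\[
 d\langle Z,\psi Z\rangle=2\big[\cQ_\psi(Z)-\langle f,\psi Z\rangle\big]dt+dM,
\]
where $M$ is a continuous local martingale with
$d[M]=2\sum_h\sigma_h^2|\xi_h^\psi(Z)|^2dt$.
\end{prp}
\begin{proof}
The matrix of covariations of $W_h$ and $\overline{W_{h'}}$ is $2tP_h$ if
$h=h'$ and zero otherwise. Hence the linear part contributes the drift
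\[
 2\sum_qc_{kq}\big(|P_kZ_q|^2-|P_qZ_k|^2\big)
\]
to $|Z_k|^2$. We multiply by $\psi_k$, sum over $k$, and exchange $k$ and $q$
in the first term; this gives $2\cQ_\psi(Z)$. The substitution used for
\eqref{comm} gives $dM=-\sum_h\sigma_h\xi_h^\psi(Z)\cdot dW_h$. Since $M$ is
real, $[M]=[M,\overline M]$, and the last formula follows.
\end{proof}

\section{The linear model}
By Proposition \ref{ito}, the linear system $dZ=d\cL(Z)$ acts on weighted
energies through $\cQ_\psi$ and $\xi^\psi$. We now estimate these two
quantities. First we check that the projections do not suppress the transfer
of energy to distant modes.

\begin{lem}\label{far}
There are absolute constants $c>0$ and $j_*\in\{1,2,\dots\}$ such that, if
$2^i\ge2^{j_*}|k|$ and $k\cdot z=0$, then
\[
 \sum_{q\in\Lambda_i}|P_{k-q}k|^2|P_qz|^2\ge c\,2^{id}|k|^2|z|^2 .
\]
\end{lem}
\begin{proof}
Separating real and imaginary parts, we may take $z$ real and $|z|=1$.
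We have $|q|/2\le|k-q|\le2|q|$, so $|P_{k-q}k|\ge|P_qk|/2$ by \eqref{geom}.
If the angle between $q$ and $k/|k|+z$ is at most $\pi/12$, then
$|P_qk|\ge|k|/2$ and $|P_qz|\ge1/2$. The part of this cone where
$2^i\le|q|<2^{i+1}$ contains a ball of radius $c2^i$. For $j_*$ large, it
therefore contains at least $c2^{id}$ lattice points.
\end{proof}

\subsection{Coercivity}
Set $D_k=|k|^{2-2\gamma}$ under \eqref{Ng} and
$D_k=|k|^2\lambda_k^{-\beta}$ under \eqref{N0}.

\begin{prp}\label{coer}
Let $\psi_k=|k|^{-2\kappa}$ with $\frac d2<\kappa<\frac d2+1-\gamma$. Then
\begin{equation}\label{coercive}
 Q_\psi(k,z)\le(C-cD_k)\psi_k|z|^2\qquad\text{whenever }k\cdot z=0 .
\end{equation}
Under \eqref{N0} this holds also for $\psi_k=\lambda_k^{-b}$, $0<b\le1$.
\end{prp}
\begin{proof}
Since $\psi$ is bounded and $\Sigma<\infty$, only large $|k|$ need be
considered. The case \eqref{Ng} is proved in the Appendix. Assume \eqref{N0}
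and $|z|=1$.

The positive terms of $Q_\psi(k,z)$ have $|q|<|k|$. For such $q$, both
weights satisfy $\psi_q\le(|k|/|q|)^\mu\psi_k$ with $0<\mu<d+2$, namely
$\mu=2\kappa$ or $\mu=1$. We separate $|q|\le|k|/2$ from $|k|/2<|q|<|k|$.
In the second range $\psi_q-\psi_k\le C\psi_k|k-q|/|k|$. Thus the positive
terms add up to at most
\[
 C\psi_k|k|^{\mu-d}\lambda_k^{-1-\beta}\sum_{|q|\le|k|/2}|q|^{2-\mu}
 +C\psi_k|k|\sum_{|h|\le2|k|}|h|^{1-d}\lambda_h^{-1-\beta}
 \le C\lambda_k^{-1}D_k\psi_k .
\]
Among the negative terms we keep those with $q\in\Lambda_i$,
$i\ge3\lambda_k$. For these, $|q|\ge e|k|^2$ and $\lambda_q\ge2\lambda_k$,
so that $\psi_k-\psi_q\ge c\psi_k$. By Lemma \ref{far} their sum is at most
\[
 -c\psi_k|k|^2\sum_{i\ge3\lambda_k}i^{-1-\beta}\le-cD_k\psi_k .
\]
Since $\lambda_k\to\infty$, the negative terms prevail.
\end{proof}

\subsection{The energy of a dyadic shell}
In this subsection $d=3$ and
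\begin{equation}\label{kra}
 \sigma_h^2=\gamma\nu\,|h|^{-3-2\gamma},\qquad \nu>0,\quad0<\gamma\le\tfrac14 .
\end{equation}
With this normalization $\Sigma$ is comparable to $\nu$, uniformly in
$\gamma$. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on
$[1,2]$ and to $0$ outside $[\frac12,4]$. Given $j\ge0$, we write
$\chi_k=\chi(2^{-j}|k|)$, $\vartheta_k=\min(1,2^{-j}|k|)$ and
\[
 E_j(Z)=\sum_k\chi_k^2|Z_k|^2,\qquad F_j(Z)=\sum_k\vartheta_k^2|Z_k|^2 .
\]
Notice that
\begin{equation}\label{EF}
 \|\Delta_jZ\|^2\le E_j\le4F_j,\qquad
 F_j\le4\sum_{i\ge0}\min(1,4^{i-j})E_i .
\end{equation}
In the next statement, the gain of energy and its fluctuations carry a factor
$\gamma$, while the loss does not.

\begin{prp}\label{shell}
Let $\psi_k=\chi_k^2$. With constants independent of $j,\gamma,\nu$, we have
for $u,Z\in H$
\begin{align}
 \cQ_\psi(Z)&\le\nu4^{(1-\gamma)j}\big(-cE_j(Z)+C\gamma F_j(Z)\big),
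 \label{sh1}\\
 \sum_h\sigma_h^2|\xi_h^\psi(Z)|^2&\le C\gamma\nu4^{(1-\gamma)j}F_j(Z)^2,
 \label{sh2}\\
 |\langle B(u,Z),\psi Z\rangle|&\le C2^{5j/2}F_j(u)^{1/2}F_j(Z).\label{sh3}
\end{align}
\end{prp}
\begin{proof}
From \eqref{kra},
\begin{equation}\label{sig}
 \sum_{|h|\le2^j}\sigma_h^2\vartheta_h+2^{3j}\sup_{|h|>2^j}\sigma_h^2
 \le C\gamma\nu4^{-\gamma j}.
\end{equation}
Let $h+q=k$. Then $|\psi_k-\psi_q|\le C\vartheta_h(\chi_k+\chi_q)$. If
$\chi_q\ne0$, \eqref{geom} gives $|P_hk|\le2^{j+2}\vartheta_k$, and likewise
with $k$ and $q$ exchanged.

A positive term of $Q_\psi(k,z)$ has $\chi_q\ne0$, and there are at most
$C2^{3j}$ such $q$. By \eqref{sig} these terms add up to at most
\[
 C4^j\vartheta_k^2|z|^2\sum_{q:\,\chi_q\ne0}\sigma_{k-q}^2\vartheta_{k-q}
 \le C\gamma\nu4^{(1-\gamma)j}\vartheta_k^2|z|^2 .
\]
If $\chi_k\ne0$, we keep the negative terms with $q\in\Lambda_i$,
$i\ge j+2+j_*$. For these $\psi_q=0$, and by Lemma \ref{far} their sum is at
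most
\[
 -c\gamma\nu4^j\chi_k^2|z|^2\sum_{i\ge j+2+j_*}4^{-\gamma i}
 \le-c\nu4^{(1-\gamma)j}\chi_k^2|z|^2,
\]
because $1-4^{-\gamma}\le\gamma\log4$. This proves \eqref{sh1}.

The same pointwise bounds give
\[
 |\xi_h^\psi(Z)|\le C2^j\vartheta_ha_h,\qquad
 a_h=\sum_{k-q=h}\chi_k|Z_k|\,\vartheta_q|Z_q| .
\]
By Cauchy--Schwarz, $a_h^2\le E_jF_j\le4F_j^2$. By Young's convolution
inequality,
\[
 \sum_ha_h^2\le\Big(\sum_k\chi_k|Z_k|\Big)^2F_j\le C2^{3j}F_j^2 .
\]
We use the first bound for $|h|\le2^j$ and the second for $|h|>2^j$; then
\eqref{sig} yields \eqref{sh2}. The second bound, \eqref{comm} and
Cauchy--Schwarz in $h$ yield \eqref{sh3}.
\end{proof}

\section{The nonlinear model}
Let $U$ be a filter of order $p$. We consider two situations, and in each we
measure the size of a process by a quantity $\cN_t$.

\smallskip\noindent\emph{Subcritical case.} A number $\rho\in[0,1)$ is given
with $\rho+2p>\frac d2-1+2\gamma$, and
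\[
 \cN_t(Y)=\sup_{t'\le t}\|Y(t')\|_\rho .
\]
\emph{Critical case.} Condition \eqref{N0} holds, $2p=\frac d2-1$, and
\[
 \cN_t(Y)=\sup_{t'\le t}\|Y(t')\|+\int_0^tG(Y(t'))\,dt' .
\]

\subsection{Pathwise uniqueness}
We prove a stability estimate for approximate solutions. As in \cite{BG},
it will provide strong existence as well as uniqueness.

\begin{prp}\label{stab}
In either case there is $\kappa>d/2$ such that, for all $T,K,\eps>0$, some
$\eta>0$ has the following property. Let $\tau\le T$ be a stopping time and
$n\ge1/\eta$. Let $Y,Y'$ be admissible and satisfy \eqref{sys} on $[0,\tau]$
for $|k|\le n$, with an additional term $g_k\,dt$ in the equation of $Y'$,
where $g$ is a progressive $H^{-2\kappa}$-valued process. If
$\|Y(0)-Y'(0)\|_{-\kappa}\le\eta$, then the event
\[
 \Big\{\sup_{t\le\tau}\|Y-Y'\|_{-\kappa}>\eps,\quad
 \cN_\tau(Y)+\cN_\tau(Y')\le K,\quad
 \int_0^\tau\|g\|_{-2\kappa}\,dt\le\eta\Big\}
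\]
has probability at most $\eps$.
\end{prp}
\begin{proof}
We may assume $\eps\le K$ and $\cN_0(Y)+\cN_0(Y')\le K$, since otherwise the
event is empty. We stop at the first time when one of the last two conditions
fails. This does not change $\tau$ on the event, so we may assume that these
conditions hold for all times $t<\tau$. Set
\[
\begin{gathered}
 w=Y-Y',\qquad f=B(U(Y),w)+B(U(Y)-U(Y'),Y'),\\
 \psi_k=|k|^{-2\kappa},\qquad X=\langle w,\psi w\rangle .
\end{gathered}
\]
Then $\|w\|\le K$ on $[0,\tau]$, and $dw_k=-(f_k+g_k)dt+d\cL_k(w)$ for
$|k|\le n$. Let $A=e^4(K^2+1)$ and $\varpi(x)=x\log(A/x)$. On $[0,K^2+1]$ the
function $\varpi$ is increasing and $\varpi(x)\ge x$.

\smallskip\noindent\emph{Step 1.} We claim that, for a suitable
$\kappa\in(\frac d2,\frac{d+1}2)$,
\begin{equation}\label{osg}
 2\cQ_\psi(w)+2|\langle f,\psi w\rangle|\le\Gamma(t)\,\varpi(X),
 \qquad\text{with }\Gamma\ge0,\quad\int_0^\tau\Gamma\,dt\le C .
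\end{equation}
Here and below $C$ is deterministic and independent of $n$ and $\eta$.

In the subcritical case put $a=\frac12(1+\frac d2-\rho-2p)<1-\gamma$.
A filter of order $p$ has also every order in $[0,p]$, so we may lower $p$
and assume $a>0$. Choose $\kappa$ with
$0<\kappa-\frac d2<\min(1-a,1-\gamma,\frac12)$. By \eqref{tri1} and
\eqref{tri2}, $|\langle f,\psi w\rangle|\le CK\|w\|_{a-\kappa}^2$. Since
$|k|^{2a}=o(D_k)$, Proposition \ref{coer} bounds the left hand side of
\eqref{osg} by $CX$.

In the critical case take $\kappa=\frac d2+\frac14$ and write
$\bar G=G(Y)+G(Y')$. We apply Lemma \ref{tri} i) with $\rho=1-\delta$ and
$a=(1+\delta)/2$. Its constant is uniform for $0\le\delta\le\frac14$. By
\eqref{log}, for $0<\delta\le\frac14$,
\[
 2|\langle f,\psi w\rangle|\le
 C\delta^{-1/4}\bar G^{1/2}\sum_k|k|^{1+\delta}\psi_k|w_k|^2 .
\]
Let $c$ be the constant in \eqref{coercive}. Young's inequality,
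$\beta<\frac12$ and \eqref{log} give
\[
\begin{split}
 C\delta^{-1/4}\bar G^{1/2}|k|^{1+\delta}
 &\le c|k|^2\lambda_k^{-1/2}+C\delta^{-1/2}\bar G\lambda_k^{1/2}|k|^{2\delta}\\
 &\le cD_k+C\delta^{-1}\bar G|k|^{3\delta}.
\end{split}
\]
By Proposition \ref{coer} and H\"older's inequality, the left hand side of
\eqref{osg} is at most
\[
 CX+C\delta^{-1}\bar G\,X\,(A/X)^{3\delta/(2\kappa)} .
\]
If $X=0$ there is nothing to prove. Otherwise we choose
$\delta=1/\log(A/X)\le\frac14$ and obtain \eqref{osg} with
$\Gamma=C(1+\bar G)$.

\smallskip\noindent\emph{Step 2.} Let $\psi^n=\psi1_{|k|\le n}$ and
$X_n=\langle w,\psi^nw\rangle$. By \eqref{Qbound} and \eqref{crude},
\[
 |\cQ_{\psi-\psi^n}(w)|+|\langle f,(\psi-\psi^n)w\rangle|
 \le C\big(n^{2-2\kappa}+n^{1+d/2-2\kappa}\big)\le Cn^{d-2\kappa}.
\]
Put $\zeta=\eta^{2\kappa-d}$. For small $\eta$ we have $\eta\le\zeta\le1$,
$X_n(0)\le\zeta$ and $X\le X_n+K^2\eta^{2\kappa}\le X_n+\zeta$. Hence
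Proposition \ref{ito} gives, on $[0,\tau]$,
\[
 dX_n\le\big[\Gamma\varpi(X_n+\zeta)+C\zeta+2K\|g\|_{-2\kappa}\big]dt+dM .
\]
The function $\Phi(x)=\int_0^xdx'/\varpi(x'+\zeta)$ is increasing and
concave on $[0,K^2]$, and $\Phi'\le1/\zeta$. By It\^o's formula,
\[
 0\le\Phi(X_n(t\wedge\tau))\le C+M'(t)
\]
for a continuous local martingale $M'$ starting from $0$. The maximal
inequality for nonnegative supermartingales yields
\[
 \PP\Big(\sup_{t\le\tau}X_n\ge\eps^2/2\Big)\le C/\Phi(\eps^2/2).
\]
Since $1/\varpi$ is not integrable at $0$, the right hand side tends to zero
with $\eta$. As $X\le X_n+\zeta$, the proof is complete.
\end{proof}

Taking $g=0$, and letting $\eps\to0$ and then $K\to\infty$, we obtain

\begin{cor}\label{uniq}
In either case, let $Y,Y'$ be solutions on $[0,\tau]$ with $Y(0)=Y'(0)$.
If $\cN_{\tau\wedge T}(Y)$ and $\cN_{\tau\wedge T}(Y')$ are a.s.\ finite for
every $T$, then $Y=Y'$ on $[0,\tau]$ a.s.
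\end{cor}

\subsection{Existence of a strong solution}
Given $y\in H$, let $Y^n$ solve \eqref{sys} with $Y^n_k(0)=y_k$ for
$|k|\le n$, while $Y^n_k=0$ for $|k|>n$. We stress that the sum over $q$ in
the It\^o correction is not truncated. This is a finite dimensional equation
with locally Lipschitz coefficients.

Let $\psi$ be any weight. Replacing it by $\psi1_{|k|\le n}$ leaves
$\xi^\psi(Y^n)$ unchanged and does not increase $\cQ_\psi(Y^n)$. Therefore
Proposition \ref{ito} gives
\begin{equation}\label{gal}
 d\langle Y^n,\psi Y^n\rangle\le
 2\big[\cQ_\psi(Y^n)-\langle B(U(Y^n),Y^n),\psi Y^n\rangle\big]dt+dM,
\end{equation}
where the inequality concerns the drift and
$d[M]=2\sum_h\sigma_h^2|\xi_h^\psi(Y^n)|^2dt$. For $\psi=1$ both $\cQ_\psi$
and $\xi^\psi$ vanish. By \eqref{comm}, $\|Y^n(t)\|\le\|y\|$, and $Y^n$ is
global.

\begin{prp}\label{exist}
In either case, suppose that the sequence $\cN_T(Y^n)$ is bounded in
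probability for every $T$. Then $Y^n$ converges in probability in
$C([0,T];H^{-\kappa})$, for every $T$, to a global energy controlled strong
solution $Y$ with $Y(0)=y$ and $\cN_T(Y)<\infty$ a.s.
\end{prp}
\begin{proof}
For $n'\ge n$, both $Y^n$ and $Y^{n'}$ satisfy \eqref{sys} for $|k|\le n$.
By Proposition \ref{stab} the sequence is Cauchy in probability. Its limit
$Y$ is adapted to the Brownian filtration. Along an a.s.\ convergent
subsequence, Fatou's lemma gives $\|Y(t)\|\le\|y\|$ and
$\cN_T(Y)\le\liminf\cN_T(Y^n)<\infty$ a.s.

Fix $k$. Since $\sum_qc_{kq}<\infty$, dominated convergence gives
\[
 \E\int_0^T\sum_qc_{kq}|Y^n_q-Y_q|^2dt\to0,
\]
so the stochastic integrals converge. The It\^o corrections clearly converge.
Next, $U(Y^n)\to U(Y)$ in probability in $L^2(0,T;H)$. If $p>0$, this follows
from the convergence of $Y^n$ in every $H^r$ with $r<0$. If $p=0$, then
$\cN_T$ controls the norm of $L^2(0,T;H^r)$ for some $r>0$, and we
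interpolate. By \eqref{crude} and the weak convergence of $Y^n(t)$ in $H$,
the integrals of $B_k$ converge too.
\end{proof}

We come to the main result for data of finite energy.

\begin{thm}\label{main}
Let $d\in\{2,3\}$, $\alpha>0$, $U=(1-\alpha\Delta)^{-p}$ and $y\in H$.

i) Assume \eqref{Ng} or \eqref{N0}, and $p>\frac{d-2}4+\gamma$. Then
\eqref{sys} has a global energy controlled strong solution starting from $y$.
It is unique, pathwise and in law, among all solutions.

ii) Assume \eqref{N0} and $p=\frac{d-2}4$. Then \eqref{sys} has a global
energy controlled strong solution starting from $y$ such that
\begin{equation}\label{reg}
 \E\int_0^TG(Y)\,dt<\infty\qquad\text{for every }T .
\end{equation}
It is unique, pathwise and in law, among the solutions for which
$\int_0^TG(Y)\,dt<\infty$ a.s.\ for every $T$.

In both cases, if the initial data converge weakly in $H$, the solutions
converge in probability in $C([0,T];H^r)$ for all $r<0$.
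\end{thm}
\begin{proof}
Statement i) is the subcritical case with $\rho=0$, where
$\cN_T(Y^n)\le\|y\|$. Thus Proposition \ref{exist} applies.

For ii) take $\psi_k=\lambda_k^{\beta-1/2}$ in \eqref{gal}. By Proposition
\ref{coer} and \eqref{tri3}, the drift is at most
\[
 \sum_k\big(C-cD_k+C\|y\|\,|k|^2\lambda_k^{-1}\big)\psi_k|Y^n_k|^2 .
\]
Now $|k|^2\lambda_k^{-1}=o(D_k)$ and $D_k\psi_k=|k|^2\lambda_k^{-1/2}$.
Taking expectations,
\begin{equation}\label{regn}
 \sup_n\E\int_0^TG(Y^n)\,dt\le C(1+T).
\end{equation}
The constant depends only on the noise, on a bound for $\|y\|$, and on a
bound $|U(Z)_h|\le C|h|^{1-d/2}|Z_h|$. Proposition \ref{exist} applies in the
critical case, and \eqref{reg} follows from Fatou's lemma.

Pathwise uniqueness is Corollary \ref{uniq}. It shows that, on any filtered
space, a solution in the stated class is the limit of the processes $Y^n$.
Their laws do not depend on the space, whence uniqueness in law. Finally, the
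bounds on $\cN_T$ are uniform for $y$ in a ball of $H$, so the last claim
follows from Proposition \ref{stab} and interpolation.
\end{proof}

\subsection{The 3D Euler equations}
For $d=3$ and $p=0$ the subcritical case requires $\rho>\frac12+2\gamma$, so
we have to propagate a norm of positive order. Fix
\begin{equation}\label{par}
 \tfrac12<\rho<s<1,\qquad\text{an integer $m$ with }s+\tfrac1m<1,
\end{equation}
and let $\rho'=(\rho+s)/2$.

\begin{prp}\label{besov}
There are positive constants $\gamma_0\le\frac14(\rho-\frac12)$, $c_1,c_2,C$,
depending only on $\rho,s,m$, with the following property. Assume \eqref{kra}
with $\gamma\le\gamma_0$. Let $y\in H^s$, $R>0$, and let the filter satisfy
\begin{equation}\label{cut}
 \|\Delta_jU(Z)\|\le R\,2^{-\rho j}\qquad\text{for all $j$ and }Z\in H .
\end{equation}
Then, for all $n$ and $x>0$,
\begin{equation}\label{tail}
 \PP\Big(\sup_{t\ge0}e^{(c_2\nu-b_R)t}\|Y^n(t)\|_{\rho'}>x\Big)
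 \le C\big(\|y\|_s/x\big)^{2m}.
\end{equation}
Here $b_R\ge0$ does not depend on $n,y,U$, and $b_R=0$ if $R\le c_1\nu$.
\end{prp}
\begin{proof}
Write $E_j,F_j$ for $E_j(Y^n),F_j(Y^n)$ and set
\[
 \Psi_r=\sum_{j\ge0}(4^{rj}E_j)^m,
\]
which is a finite sum. By \eqref{EF}, the sequence $4^{rj}F_j$ is bounded by
the convolution of $4^{rj}E_j$ with the kernel $4\min(4^{rl},4^{(r-1)l})$,
$l\in\Z$. This kernel is summable for $0<r<1$. Therefore
\begin{equation}\label{hardy}
 \sum_j(4^{rj}F_j)^m\le C\Psi_r\qquad\text{uniformly for }s\le r\le s+\tfrac1m .
\end{equation}

From \eqref{cut} and $0<\rho<1$ we get $F_j(U(Z))\le CR^24^{-\rho j}$. Put
$\eps_0=\frac12(\rho-\frac12)$. For $\gamma\le\eps_0/2$ we have
$2^{(5/2-\rho)j}\le4^{(1-\gamma)j}2^{-\eps_0j}$. So \eqref{gal} and
Proposition \ref{shell} give
\[
\begin{gathered}
 dE_j\le4^{(1-\gamma)j}\big[-c\nu E_j+C(\gamma\nu+R2^{-\eps_0j})F_j\big]dt+dM_j,\\
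 d[M_j]\le C\gamma\nu4^{(1-\gamma)j}F_j^2\,dt .
\end{gathered}
\]
We apply It\^o's formula to $E_j^m$ and use $E_j\le4F_j$ in the positive
terms. Then we multiply by $4^{smj}$ and sum. With $s'=s+(1-\gamma)/m$ we
obtain
\[
 d\Psi_s\le\Big[-2c_0\nu\Psi_{s'}
 +C\sum_j(\gamma\nu+R2^{-\eps_0j})(4^{s'j}F_j)^m\Big]dt+dM
\]
for some $c_0>0$ and a continuous local martingale $M$.

By \eqref{hardy} we can fix $c_1>0$ so small that
$2c_1C\sum_j(4^{s'j}F_j)^m\le c_0\Psi_{s'}$. Let
$\gamma_0=\min(c_1,\eps_0/2)$. The indices with $R2^{-\eps_0j}\le c_1\nu$
then contribute at most $c_0\nu\Psi_{s'}$. The other indices are finitely
many, and there are none if $R\le c_1\nu$. By \eqref{hardy} with $r=s$, they
contribute at most $2mb_R\Psi_s$ for some $b_R$ as in the statement. Since
$\Psi_{s'}\ge\Psi_s$, the process
\[
 e^{(c_0\nu-2mb_R)t}\,\Psi_s(t)
\]
is a nonnegative supermartingale. Finally $\Psi_s(0)\le C\|y\|_s^{2m}$, and
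$\|Y^n\|_{\rho'}^{2m}\le C\Psi_s$ because $\rho'<s$. The maximal inequality
gives \eqref{tail} with $c_2=c_0/(2m)$.
\end{proof}

\begin{thm}\label{euler3}
Let $d=3$, let $U$ be the identity, and let $\rho,s,m$ be as in \eqref{par}.
There are positive constants $\gamma_0,c_1,c_2,C$, depending only on
$\rho,s,m$, such that the following holds for the noise \eqref{kra} with any
$\gamma\le\gamma_0$ and $\nu>0$. For every $y\in H^s$ there are a stopping
time $\tau>0$ and a process $Y\in C([0,\tau);H^\rho)$, $Y(0)=y$, with these
properties.

i) There are stopping times $\tau_R\uparrow\tau$ such that
$Y(\cdot\wedge\tau_R)$ is an energy controlled strong solution on
$[0,\tau_R]$. On $\{\tau<\infty\}$ we have $\sup_{t<\tau}\|Y(t)\|_\rho=\infty$.

ii) Let $\tau'$ be a bounded stopping time and $Y'$ a solution on $[0,\tau']$
with $Y'(0)=y$ and $\sup_{t\le\tau'}\|Y'\|_\rho<\infty$ a.s. Then a.s.\
$\tau'<\tau$ and $Y'=Y$ on $[0,\tau']$.

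iii) We have
\[
 \PP\Big(\tau=\infty\text{ and }\|Y(t)\|_\rho\le c_1\nu e^{-c_2\nu t}
 \text{ for all }t\Big)\ge1-C\big(\|y\|_s/\nu\big)^{2m}.
\]
\end{thm}
\begin{proof}
Define $\Theta_RZ$ by projecting each $\Delta_jZ$ onto the ball of radius
$R2^{-\rho j}$ in $\Delta_jH$. These projections are $1$-Lipschitz, so
$\Theta_R$ is a filter of order $0$ with $C_U=8$. It satisfies \eqref{cut},
and $\Theta_RZ=Z$ when $\|Z\|_\rho\le R$.

Since $\rho>\frac12+2\gamma$, we are in the subcritical case. By Propositions
\ref{besov} and \ref{exist}, system \eqref{sys} with the filter $\Theta_R$
has a global energy controlled strong solution $Y^R$. By Fatou's lemma, $Y^R$
satisfies \eqref{tail}. Its paths are thus locally bounded in $H^{\rho'}$,
hence continuous in $H^\rho$. Let
\[
 \tau_R=\inf\{t:\|Y^R(t)\|_\rho\ge R\}.
\]
On $[0,\tau_R]$ the process $Y^R$ solves the Euler system, and $\tau_R>0$ if
$R>\|y\|_\rho$. For $R<R'$, Corollary \ref{uniq} gives $Y^R=Y^{R'}$ up to
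$\tau_R\wedge\tau_{R'}$, and therefore $\tau_R\le\tau_{R'}$ a.s. We let
$R\to\infty$ along the integers and set $\tau=\lim\tau_R$ and $Y=Y^R$ on
$[0,\tau_R]$. As $\|Y(\tau_R)\|_\rho\ge R$ when $\tau_R$ is finite, i)
follows.

In ii), Corollary \ref{uniq} gives $Y'=Y$ up to $\tau'\wedge\tau_R$. Hence
$\tau_R>\tau'$ as soon as $R>\sup_{t\le\tau'}\|Y'\|_\rho$.

For iii), apply \eqref{tail} to $Y^R$ with $R=c_1\nu$ and $x=R/2$. Outside
the event in \eqref{tail} we have $\tau_R=\infty$ and $Y=Y^R$.
\end{proof}

\subsection{The limit $\alpha\to0$}
Let $J_\alpha=(1-\alpha\Delta)^{-1}$. For a fixed noise and fixed $y$, let
$Y^\alpha$ be the solution of the Leray-$\alpha$ model given by Theorem
\ref{main} i) with $p=1$.

\begin{thm}\label{limit}
Let $T>0$ and $\alpha\to0$.

i) If $Y$ is the solution of the 2D Euler equations given by Theorem
\ref{main} ii), then $Y^\alpha\to Y$ in probability in $L^2(0,T;H)$.

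ii) If $(Y,\tau)$ is as in Theorem \ref{euler3}, then
$\sup_{t\le T}\|Y^\alpha-Y\|_\rho\to0$ in probability on the event
$\{T<\tau\}$.
\end{thm}
\begin{proof}
We use that $\|(1-J_\alpha)Z\|\le\alpha^{1/4}\|Z\|_{1/2}$.

i) Since $|(J_\alpha Z)_h|\le|Z_h|$, estimate \eqref{regn} holds for
$Y^\alpha$ uniformly in $\alpha$. Moreover $Y^\alpha$ solves the Euler system
with the additional term $g=B((1-J_\alpha)Y^\alpha,Y^\alpha)$. By
\eqref{crude} and \eqref{log}, $\E\int_0^T\|g\|_{-2\kappa}dt\le C\alpha^{1/4}$.
Proposition \ref{stab} gives convergence in $C([0,T];H^{-\kappa})$, and we
interpolate with the bound in $L^2(0,T;H^{1/2})$.

ii) The filter $J_\alpha\Theta_R$ satisfies \eqref{cut}. Hence the
corresponding solution $Y^{R,\alpha}$ exists and satisfies \eqref{tail}
uniformly in $\alpha$. It solves the system with filter $\Theta_R$, up to a
term $g$ with $\|g\|_{-2\kappa}\le CR\|y\|\alpha^{1/4}$. By Proposition
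\ref{stab} and interpolation, $Y^{R,\alpha}\to Y^R$ in probability in
$C([0,T];H^\rho)$. So, on $\{T<\tau_R\}$ and outside an event whose
probability tends to zero, $\sup_{t\le T}\|Y^{R,\alpha}\|_\rho<R$. Until its
norm reaches $R$, the process $Y^{R,\alpha}$ solves the Leray-$\alpha$ model,
and it equals $Y^\alpha$ by Corollary \ref{uniq}. This proves the claim on
$\{T<\tau_R\}$. It remains to let $R\to\infty$.
\end{proof}

\begin{remark}
i) The coefficients $\sigma_h=\sigma(1+\alpha|h|^2)^{-p}$ of \cite{BBF}
correspond to $\gamma=2p-\frac d2$. Theorem \ref{main} i) covers them for
$\frac d4<p<\frac{d+2}4$. Smoother noises, with $\gamma\ge1$, are not
considered here.
\\ii) Theorem \ref{main} involves only the tail of the coefficients. The
noise may be arbitrarily small and may vanish on any finite set of modes.
\\iii) The decay in Theorem \ref{euler3} iii) shows that the formal
conservation of energy does fail.
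\\iv) We do not know whether uniqueness in Theorems \ref{main} ii) and
\ref{euler3} extends to all energy controlled solutions.
\end{remark}

\section{The formulation in SPDE}
Let $v(t,x)=\sum_kY_k(t)e^{ik\cdot x}$. Then $\langle\cdot,\cdot\rangle$ is
the scalar product of $L^2(\mathbb T;\R^d)$ for the normalized measure, and
$W$ is an $H$-valued Wiener process. The It\^o correction is the symmetric
operator
\[
 (\mathcal A\phi)_k=-\sum_qc_{kq}P_kP_q\phi_k,\qquad
 \|\mathcal A\phi\|\le\Sigma\|\phi\|_2 .
\]

\begin{definition}
An admissible process $v$ solves \eqref{spde} with initial velocity $v_0$ if,
with $u=(1-\alpha\Delta)^{-p}v$,
\[
 \langle v(t),\phi\rangle=\langle v_0,\phi\rangle
 +\int_0^t\langle v,(u\cdot\nabla)\phi+\mathcal A\phi\rangle\,dt'
 +\int_0^t\langle v,(dW\cdot\nabla)\phi\rangle
\]
for all trigonometric polynomials $\phi\in H$.
\end{definition}

For $\phi$ supported on the modes $\pm k$, this identity is the $k$-th
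equation of \eqref{sys}. The two notions of solution therefore coincide, and
Theorems \ref{main} and \ref{euler3} give the following.

\begin{thm}
i) The 3D Leray-$\alpha$ model, $p=1$, with
$\sigma_h=\sigma(1+\alpha|h|^2)^{-1}$ and $\sigma\ne0$, has a pathwise unique
global strong solution for every $v_0\in H$. With a noise satisfying
\eqref{N0}, the same is true for all $p>\frac14$ in 3D and all $p>0$ in 2D.

ii) Under \eqref{N0}, the 2D Euler equations and the 3D model with
$p=\frac14$ have, for every $v_0\in H$, a pathwise unique global strong
solution such that $G(v)$ is locally integrable in time.

iii) Let $\rho,s,m$ be as in \eqref{par} and assume \eqref{kra} with
$\gamma\le\gamma_0$. For every $v_0\in H^s$, the 3D Euler equations have a
pathwise unique maximal strong solution, continuous in $H^\rho$. It is global
with probability at least $1-C(\|v_0\|_s/\nu)^{2m}$.

All these solutions satisfy $\|v(t)\|\le\|v_0\|$.
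\end{thm}

\section{Appendix}
We prove Proposition \ref{coer} under \eqref{Ng}. The lattice sum is compared
with an integral, whose sign is found by an inversion. This change of
variables is the Zakharov transformation of wave turbulence \cite{ZLF}.

\begin{proof}
We may take $z$ real and $|z|=1$. By compactness, it is enough to consider
sequences with $N=|k_n|\to\infty$, $\omega_n=k_n/N\to\omega$ and $z_n\to z$,
where $k_n\cdot z_n=0$, and to show that
$Q_\psi(k_n,z_n)/(D_{k_n}\psi_{k_n})$ has a negative limit.

Write $q=k_n+Nx$ and $s_h=|h|^{d+2\gamma}\sigma_h^2$. The sequence $s_h$ is
even, bounded and tends to $\sigma_*$. The ratio above equals
\[
 N^{-d}\sum_{x\in N^{-1}\Z^d\setminus\{0,-\omega_n\}}
 s_{Nx}\,|x|^{-d-2\gamma}|P_x\omega_n|^2\varphi_n(x),
\]
where
$\varphi_n(x)=|P_{\omega_n+x}z_n|^2\big(|\omega_n+x|^{-2\kappa}-1\big)$.
Let $0<r<\frac14$. Three regions give small contributions, uniformly in $n$.
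\begin{itemize}
\item For $|x|\le r$ we pair $x$ with $-x$. Since $\varphi_n$ is smooth there
and $\varphi_n(0)=0$, we have $|\varphi_n(x)+\varphi_n(-x)|\le C|x|^2$. The
contribution is $O(r^{2-2\gamma})$.
\item For $|x+\omega_n|\le r$ we use $|P_x\omega_n|\le|x+\omega_n|$, so the
terms are $O(|x+\omega_n|^{2-2\kappa})$. As $-\omega_n$ belongs to
$N^{-1}\Z^d$, the contribution is $O(r^{d+2-2\kappa})$.
\item For $|x|\ge1/r$ the contribution is $O(r^{2\gamma})$.
\end{itemize}
What remains is a Riemann sum of uniformly convergent continuous functions.
We let $n\to\infty$ and then $r\to0$. With $\zeta=\omega+x$ and
\eqref{geom}, the limit is $\sigma_*I$, where
\[
 I=\lim_{r\to0}\int_{|\zeta-\omega|>r}\mathcal K(\zeta)
 \big(|\zeta|^{-2\kappa}-1\big)d\zeta,\qquad
 \mathcal K(\zeta)=\frac{|\zeta|^2|P_\zeta\omega|^2|P_\zeta z|^2}
 {|\zeta-\omega|^{d+2+2\gamma}} .
\]
The excluded ball may be replaced by the set
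$\{|\zeta-\omega|\le r|\zeta|^{1/2}\}$. Indeed, their symmetric difference
has volume $O(r^{d+1})$, and there the integrand is $O(r^{1-d-2\gamma})$.

The inversion $\zeta^*=\zeta/|\zeta|^2$ satisfies
$|\zeta^*-\omega|=|\zeta-\omega|/|\zeta|$ and $P_{\zeta^*}=P_\zeta$, and its
Jacobian is $|\zeta|^{-2d}$. Hence it preserves the new excluded set, and
\[
 \mathcal K(\zeta^*)\,d\zeta^*=|\zeta|^{-\mu}\mathcal K(\zeta)\,d\zeta,
 \qquad\mu=d+2-2\gamma .
\]
Mapping the region $|\zeta|<1$ onto $|\zeta|>1$, we find
\[
 I=-\int_{|\zeta|>1}\mathcal K(\zeta)\big(1-|\zeta|^{-2\kappa}\big)
 \big(1-|\zeta|^{2\kappa-\mu}\big)d\zeta .
\]
This is negative, because $0<2\kappa<\mu$.
\end{proof}

\end{document}
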